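# $p$-ellipticity and the existence of eigenvalues for divergence form operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider scalar second order divergence form operators with complex coefficients and Dirichlet conditions on bounded open subsets of $\mathbb R^d$, $d\ge3$. We prove that $p$-ellipticity forces the existence of an eigenvalue if and only if $|1-2/p|\ge\cos(\pi/d)$. In this range the eigenvalue counting function has Weyl order. Outside of it there are operators with empty spectrum, and their angle can be arbitrarily close to the Keldysh–Lidskii angle $\pi/d$. For $d\ge5$ we also show that on every open set even real coefficients can lead to incomplete root vectors.

## 1. Introduction and main results

Fix a non-empty bounded open set $O\subseteq\mathbb R^d$. We call a measurable function $A:O\to\mathbb C^{d\times d}$ *strictly elliptic* if for some $\lambda,\Lambda>0$,
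$$|A(x)\xi|\le\Lambda|\xi|,\qquad \operatorname{Re}(A(x)\xi\mid\xi)\ge\lambda|\xi|^2\qquad(\xi\in\mathbb C^d,\ \text{a.e. }x\in O).$$
Let $L=-\operatorname{div}(A\nabla\,\cdot)$ be the operator in $L^2(O)$ given by the form $a(u,v)=\int_O(A\nabla u\mid\nabla v)\,dx$ on $W^{1,2}_0(O)$. Its angle $\omega=\sup_u|\arg a(u,u)|$ is less than $\pi/2$, so $T(t)=e^{-tL}$ is a holomorphic semigroup.

Building on work of Cialdea and Maz'ya [CM], Carbonaro–Dragičević [CD] and Dindoš–Pipher [DP] introduced $p$-ellipticity, $1<p<\infty$, as a scale between complex and real coefficients. By [CD, Prop. 5.15], a strictly elliptic $A$ is $p$-elliptic exactly when
$$\mu(A):=\operatorname*{ess\,inf}_{x\in O}\ \inf_{(A(x)\xi\mid\bar\xi)\neq0}\frac{\operatorname{Re}(A(x)\xi\mid\xi)}{|(A(x)\xi\mid\bar\xi)|}>\Big|1-\frac2p\Big|.\tag{1}$$
Egert [E, Thm. 1] proved that for $d\ge3$ the semigroup is then bounded and holomorphic on $L^q(O)$ whenever
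$$|1/2-1/q|\le 1/d+(1-2/d)\,|1/2-1/p|.\tag{2}$$

We ask what $p$-ellipticity says about the spectrum of $L$, and hence about the behaviour of $T$ for large times. Since $L$ has compact resolvent, its spectrum consists of isolated eigenvalues. For real $A$, positivity provides a principal eigenvalue. For complex $A$ it is not clear that there is any eigenvalue at all.

Two classical results apply. If $\omega<\pi/d$, the Keldysh–Lidskii theorem shows that the root vectors are complete; see [GK, Ch. V.6], and [Agm, Agr] for elliptic problems. For smooth operators on closed manifolds, Agranovich and Markus [AM] obtained infinitely many eigenvalues whenever a complex Weyl coefficient does not vanish. In the other direction, Seeley [Se] found an elliptic operator on the circle with empty spectrum, but its symbol is not sectorial. See [Sj, §2] for a survey. We know of no published result that decides the question for strictly elliptic operators with $\omega>\pi/d$.

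### 1.1. Main results

Let $\mathcal N(R)$ be the number of eigenvalues of $L$ of modulus at most $R$, counted with algebraic multiplicity.

**Theorem 1.** *Let $d\ge3$ and $1<p<\infty$. The following are equivalent.*

1. *$|1-2/p|\ge\cos(\pi/d)$.*
2. *For every $O$ and every $p$-elliptic $A$ we have $\mathcal N(R)\approx R^{d/2}$ for large $R$.*
3. *For every $O$ and every $p$-elliptic $A$ the operator $L$ has an eigenvalue.*

In $\mathbb R^3$ the condition is $p\ge4$ or $p\le4/3$. The main part of the proof is the following construction.

**Theorem 2.** *Let $d\ge3$ and $\pi/d<\theta<\pi/2$. There are a bounded quasiball $O\subseteq\mathbb R^d$ and a strictly elliptic $A$ with $|\arg(A(x)\xi\mid\xi)|\le\theta$ and $\mu(A)>\cos\theta$ such that $L$ has empty spectrum. Both $A$ and $\partial O$ are smooth except at one boundary point. If $\theta>\pi/(d-1)$, then $O$ can be taken to be the unit ball.*

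So the angle $\pi/d$, below which the root vectors are complete, is also the critical angle for the existence of a single eigenvalue. The positive part of Theorem 1 comes from an extension of the Agranovich–Markus theorem to measurable coefficients and arbitrary $O$. The Keldysh–Lidskii theorem cannot be used for this, because $p$-ellipticity does not control $\omega$.

**Theorem 3.** *For every strictly elliptic $A$,*
$$\lim_{h\to0}h^d\operatorname{tr}(1+h^2L)^{-d-1}=c_d\,\mathcal W(A),\qquad \mathcal W(A):=\int_O\int_{\mathbb S^{d-1}}(A(x)\xi\mid\xi)^{-d/2}\,d\xi\,dx,$$
*where $c_d>0$. If $\mathcal W(A)\ne0$, then $\mathcal N(R)\approx R^{d/2}$ for large $R$.*

One might hope that the conditions in Theorem 1 also give completeness. This fails even for real matrices, which are $p$-elliptic for all $p$.

**Theorem 4.** *Let $d\ge5$. On every $O$ there are a real strictly elliptic $A$ and an infinite-dimensional closed subspace $X\subseteq L^2(O)$ that is orthogonal to all root vectors of $L$. Moreover, $X$ is invariant under $T$, and $\|T(t)|_X\|$ decays faster than every exponential.*

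The idea behind Theorem 2 is as follows. The complex Airy operator $-\partial_x^2+ix$ has empty spectrum because of its behaviour under translations [H]; related potentials $(ix)^\alpha$ are studied in [BB]. We build a degenerate operator with a similar property on an unbounded domain, using a coefficient that is holomorphic in $x_d-ix_1$. A quasiconformal map then packs this domain into a bounded set and removes the degeneracy. The map folds a line into a curve that looks, at large scales, like a snowflake of dimension close to $d$. This is where the angle $\pi/d$ comes from.

Snowflaking quasiconformal maps appear in Tukia [T], Bonk–Heinonen [BH] and Wu [W]. Romney and Vellis [RV] construct them for dimensions arbitrarily close to $d$. We follow their scheme of nested tubes. As we need a smooth map with prescribed Jacobian, we give the construction in full.

### 1.2. Consequences

**Corollary 5.** *Let $d\ge3$ and $|1-2/p|<\cos(\pi/d)$. There is a $p$-elliptic operator on a bounded domain such that*
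$$\|T(t)\|_{L^q\to L^q}\lesssim\exp(-t^\sigma)\qquad(t\ge0)$$
*for every $q$ as in (2) and every $0<\sigma<d/(d-2)$. In particular, the spectrum is empty in each of these spaces.*

*Proof.* Take $L$ from Theorem 2 with $\cos\theta>|1-2/p|$. By (12) below, $L^{-1}$ lies in the Schatten class $\mathcal S_r$ for each $r>d/2$. It is quasinilpotent, so Carleman's inequality [DS, XI.9.25] gives $\|(z-L)^{-1}\|\lesssim\exp(C|z|^r)$ on $\mathbb C$.

Write $T(t)$ as a Cauchy integral over the boundary of $\{|\arg z|<\psi,\ \operatorname{Re}z>R\}$, where $\omega<\psi<\pi/2$. For $t,R\ge1$ this gives $\|T(t)\|_{2\to2}\lesssim R\exp(-tR+CR^r)$. Choosing $R=(t/2C)^{1/(r-1)}$ and $r$ close to $d/2$ proves the claim for $q=2$.

Condition (1) is open in $p$, so $T$ is bounded on $L^q$ in an open interval containing the range (2). Interpolation completes the proof. ∎

We do not know whether Theorem 2 holds on the ball for $\theta\le\pi/(d-1)$, which includes the ball in $\mathbb R^3$. Nor do we decide the endpoint $\omega=\pi/d$ or the case of coefficients that are continuous on all of $\overline O$.

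## 2. Notation

We write $x=(x_1,y)=(x_1,x',x_d)$ with $y\in\mathbb R^{d-1}$ and $x'\in\mathbb R^{d-2}$, and $\nabla'$ is the gradient in $x'$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$$\Pi=\{x_d>0\},\qquad\Omega=\{x_d>\langle x'\rangle\},\qquad Z(r)=\{|y|\le r\}.$$
By $B(r)$ we denote the open ball of radius $r$ about $0$ in $\mathbb R^{d-1}$. A quasiball is the image of a ball under a quasiconformal homeomorphism of $\mathbb R^d\cup\{\infty\}$.

Inner products are linear in the first entry, and complex powers are principal values. A root vector of $L$ is an element of $\ker(L-z)^k$ for some $z\in\mathbb C$ and $k\ge1$. The constants in $\lesssim$ and $\approx$ may depend on parameters that have been fixed. For Schatten classes we refer to [Si].

## 3. A change of variables

Throughout this section $n\in\{d-1,d\}$ and $1/n<\gamma<1/2$ are fixed.

**Proposition 6.** *There are a number $\beta$ with $1/n<1-\beta<\gamma$, a bounded quasiball $O$ and a point $x_*\in\partial O$ with the following property. If $\rho\in C^\infty(\overline\Omega)$ satisfies*
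$$\rho\approx x_d^{-\beta}|x|^{-\gamma},\qquad|\nabla\rho|\lesssim\rho/x_d,$$
*then there is a diffeomorphism $H:\overline\Omega\to\overline O\setminus\{x_*\}$ such that*
$$|DH(x)\xi|\approx\rho(x)|\xi|,\qquad|\det DH|=c\rho^d\tag{3}$$
*with a constant $c>0$. If $n=d-1$, then $O$ is the unit ball.*

### 3.1. A self-similar tube

In this subsection we write $t$ for $x_1$, and $\mathbb Z^n\subseteq\mathbb R^d$ is spanned by $e_1,\dots,e_n$. A *path* is an injective map $\Gamma:\mathbb Z\to\mathbb Z^n$ with $|\Gamma(j+1)-\Gamma(j)|=1$ and with $\Gamma(j)=je_1$ for $|j|\le1$. We extend it affinely between the integers.

We round all corners of $\Gamma$ in one fixed way, using a slightly smoothed quarter circle of radius $1/4$. This gives a smooth regular curve $c_\Gamma$, and $c_\Gamma(t)=\Gamma(t)$ unless $t$ is at distance less than $0.3$ from a corner. We choose the rounding convex and with curvature less than $5$. Since $(\sqrt2-1)/4<0.11$, we can also arrange that the planar region cut off at the corner lies within distance $0.11$ of the curve.

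Let $R_\Gamma(t)\in SO(d)$ be the *parallel frame* with $R_\Gamma(0)=I$. Its first column is the unit tangent, and its other columns are parallel in the normal bundle. Along a planar arc this frame rotates in the plane of the arc together with the tangent. In particular, $R_\Gamma(j+\frac12)$ preserves $\mathbb Z^n$. The map
$$E_\Gamma(t,y)=c_\Gamma(t)+R_\Gamma(t)(0,y)$$
is an embedding of $Z(1/5)$. Indeed, it embeds the piece $|t-j|\le\frac12$ into the closed unit cube centred at $\Gamma(j)$, and only the two end discs meet the boundary of that cube.

Next we define a *comb*. Let $\ell$ be a large multiple of $3$, and start with $\ell$ consecutive edges in direction $e_1$. Group them in triples. Replace the middle edge of each triple by a *finger*, which consists of $\ell$ edges in direction $e_2$, one edge parallel to the removed one, and $\ell$ edges back. On one long side of each finger repeat this with $e_3$ in place of $e_2$, and continue up to $e_n$.

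The fingers in direction $e_{k+1}$ stand on disjoint edges of a polygon in $\mathbb R^k$, so the comb is self-avoiding. It joins $0$ to $\ell e_1$ inside $[0,\ell]^n$, and the number of added edges is $\ell'=2\ell\sum_{k=1}^{n-1}(\ell/3)^k$. Put
$$M=30d\ell+1,\qquad N=M+2\ell',\qquad M=N^{1-\beta},$$
where the last equation defines $\beta$. We have $N<M^n$, and $1-\beta\to1/n$ as $\ell\to\infty$. We fix $\ell$ such that $1/n<1-\beta<\gamma$.

The *refinement* $\Gamma^+$ of a path is obtained as follows. Dilate $\Gamma$ by $M$, so that the edge from $\Gamma(j)$ to $\Gamma(j+1)$ becomes a run of $M$ edges. In this run, replace the $\ell$ edges after the first $10d\ell$, and the $\ell$ edges after the first $18d\ell$, by copies of the comb rotated by $R_\Gamma(j+\frac12)$.

These combs stay within $M/30$ of their run and more than $0.3M$ away from its ends. Hence $\Gamma^+$ is a path. There is one comb in each half of a run, and a finger does not change the parallel frame beyond it. Therefore
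$$\Gamma^+(Nt)=M\Gamma(t),\qquad R_{\Gamma^+}(Nt)=R_\Gamma(t)\qquad(t\in\mathbb Z+\tfrac12).\tag{4}$$

The restriction of $\Gamma^+$ to $[-Nj,Nj]$ depends only on that of $\Gamma$ to $[-j,j]$. The iterated refinements of the straight path thus stabilize on bounded intervals, and their limit satisfies $\Gamma^+=\Gamma$. We fix this path and write $E=E_\Gamma$.

**Lemma 7.** *There is a diffeomorphism $\Phi$ of $Z(1/8)$, equal to the identity near the boundary, such that*
$$E(\Phi(x))=M^{-1}E(Nx)\qquad\big(x\in Z(\tfrac1{5N})\big).\tag{5}$$
*The maps $\Phi-\mathrm{id}$, $D\Phi$, $D\Phi^{-1}$ and $D^2\Phi$ are bounded. If $n=d-1$, then $E$ and $\Phi$ commute with the reflection $x_d\mapsto-x_d$.*

*Proof.* *Step 1: Normalization.* Choose an increasing diffeomorphism $g$ of $\mathbb R$ with $g(t+1)=g(t)+1$ and $g(\frac12+\tau)=\frac12+N\tau/M$ for small $|\tau|$. Choose a radial diffeomorphism $h$ of $\overline{B(1/8)}$ that is the identity near the boundary and equals $Ny/M$ for $|y|\le1/(5N)$. Let $\chi\in C_0^\infty(B(1/8))$ be radial with $0\le\chi\le1$ and $\chi=1$ for $|y|\le1/(5N)$. Then
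$$\Phi_0(t,y)=\big(t+\chi(y)(g(t)-t),\,h(y)\big)$$
is a diffeomorphism of $Z(1/8)$. With $\delta=1/(5M)$ we have on $Z(\delta)$
$$E^+(t,y):=M^{-1}E\big(N\Phi_0^{-1}(t,y)\big)=c^+(t)+R^+(t)(0,y),$$
where $c^+(t)=M^{-1}c_{\Gamma^+}(Ng^{-1}(t))$ and $R^+$ is its parallel frame. By (4), $E^+=E$ near the discs $t\in\mathbb Z+\frac12$.

*Step 2: An isotopy in one cube.* Let $I=[j-\frac12,j+\frac12]$ and $U=E(I^\circ\times B(1/8))$. Thus $U$ is the part of the $1/8$-neighbourhood of $c_\Gamma$ in the open unit cube centred at $\Gamma(j)$. Since $M$ is odd, this cube is tiled by cubes of the refined grid, and it contains $E^+(I^\circ\times\overline{B(\delta)})$. Since $0.11+\delta<1/8$, the latter set lies in $U$.

We deform $c_\Gamma|_I$ into $c^+|_I$ through regular embedded arcs $c_s$ that do not move near the ends of $I$.

- First shrink the rounding at $\Gamma(j)$, if there is one, by homotheties with ratio going from $1$ to $1/M$.
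- Then grow the rounded fingers, one generation after another, by linear homotopy from their base segments. The coordinate along the base is strictly increasing until the end of the homotopy, so a growing finger is regular and embedded. It stays above its base segment in a direction not used by earlier generations of its comb, so it does not meet the rest of the arc.
- Finally adjust the parametrization.

All motion takes place in a compact subset of $U$. Each step changes planar subarcs within their planes, so the parallel frames $R_s$ do not move near either end of $I$.

Let $\eta:I\to(0,1]$ be smooth and equal to $1$ near the ends. If $\eta$ is sufficiently small outside a short neighbourhood of the ends, then by compactness all maps $c_s(t)+R_s(t)(0,\eta(t)y)$ embed $I\times\overline{B(\delta)}$ and send $I^\circ\times\overline{B(\delta)}$ into $U$. Before and after this deformation we interpolate linearly between $\eta$ and $1$. The result is an isotopy from $E$ to $E^+$ that is stationary near the end discs.

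Extend its velocity field to a smooth time-dependent vector field with compact support in $U$. The flow gives a compactly supported diffeomorphism $\Psi_j$ of $U$ with $\Psi_j\circ E=E^+$ on $I^\circ\times\overline{B(\delta)}$. If $n=d-1$, the isotopy commutes with the reflection. In that case we average the extended field with its mirror image.

*Step 3: Gluing.* Up to a rigid motion, the situation in Step 2 is determined by the vector $R_\Gamma(j-\frac12)^{-1}(\Gamma(j+1)-\Gamma(j))$. So we can choose all $\Psi_j$ from finitely many models. They combine to a map $\Psi$, and $\Phi=E^{-1}\circ\Psi\circ E\circ\Phi_0$ has the required properties. ∎

### 3.2. The snowflake map

**Lemma 8.** *There is a diffeomorphism $\Sigma$ of $\mathbb R^d$ with*
$$|D\Sigma(x)\xi|\approx\langle y\rangle^{-\beta}|\xi|,\qquad|D^2\Sigma(x)|\lesssim\langle y\rangle^{-\beta-1},\qquad\langle\Sigma(x)\rangle\approx\langle x\rangle^{1-\beta}.$$
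*If $n=d-1$, then $\Sigma(\Pi)=\Pi$.*

*Proof.* Put $\Sigma=E$ on $Z(1/8)$ and
$$\Sigma(x)=M^kE(\Phi(N^{-k}x))\qquad\text{if } N^{k-1}/8\le|y|\le N^k/8,\quad k\ge1.$$
By Lemma 7, the definitions on both sides of $|y|=N^k/8$, $k\ge0$, agree with $M^kE(N^{-k}x)$ near this cylinder. So $\Sigma$ is a local diffeomorphism. By (5) and induction, it maps $Z(N^k/8)$ bijectively onto $M^kE(Z(1/8))$. These sets exhaust $\mathbb R^d$, and hence $\Sigma$ is a diffeomorphism. The derivative bounds follow from $(M/N)^k=N^{-k\beta}$.

We have $\Sigma(Nx)=M\Sigma(x)$ outside $Z(1/8)$ and $\Sigma(Nx)=ME(\Phi(x))$ inside. Thus $\Sigma(Nx)-M\Sigma(x)$ is bounded. Iterating, we find $C$ with
$$|M^{-k}\Sigma(N^kx)-\Sigma(x)|\le C\qquad(x\in\mathbb R^d,\ k\ge0).$$
As $\Sigma$ is proper, there is $r$ with $|\Sigma(x)|\ge2C$ for $|x|\ge r$. Hence $|\Sigma(N^kx)|\approx M^k$ for $r\le|x|\le Nr$, which is the third estimate.

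If $n=d-1$, then $\Sigma$ commutes with the reflection and is the identity near $0$. So it preserves $\Pi$. ∎

*Proof of Proposition 6.* The shear $x\mapsto x-\langle x'\rangle e_d$ maps $\overline\Omega$ onto $\overline\Pi$, is bi-Lipschitz and preserves volume. We can therefore work on $\overline\Pi$, where the hypotheses read $\rho\approx\langle y\rangle^{-\beta}\langle x\rangle^{-\gamma}$ and $|\nabla\rho|\lesssim\rho/\langle y\rangle$.

Define $s>0$ by $(1-\beta)(1+s)=\gamma$. Put
$$\Theta(w)=\langle w\rangle^{s-1}w,\qquad\iota(w)=\frac{w-w_0}{|w-w_0|^2},\qquad F=\iota\circ\Theta\circ\Sigma,$$
where $w_0=\Theta(\Sigma(-e_d))$. This point lies outside the closed set $\Theta(\Sigma(\overline\Pi))$, so $|w-w_0|\approx\langle w\rangle$ on that set.

It follows that on $\Sigma(\overline\Pi)$ all singular values of $D(\iota\circ\Theta)(w)$ are comparable to $\langle w\rangle^{-1-s}$, and the logarithm of the Jacobian has gradient $O(\langle w\rangle^{-1})$. With $J=|\det DF|$, Lemma 8 gives on $\overline\Pi$
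$$|DF(x)\xi|\approx\rho(x)|\xi|,\qquad|\nabla\log J|\lesssim\langle y\rangle^{-1}+\langle x\rangle^{\beta-1}\langle y\rangle^{-\beta}\lesssim\langle y\rangle^{-1}.$$

The map $\Theta\circ\Sigma$ is quasiconformal and $\iota$ is a Möbius map. Hence $O=F(\Pi)$ is a bounded quasiball, and $F$ maps $\overline\Pi$ onto $\overline O\setminus\{0\}$. If $n=d-1$, then $O=\iota(\Pi)$ is a ball, which we normalize by a similarity.

We correct the Jacobian by Moser's method [M]. Choose $c$ with $\int_\Pi(c\rho^d-J)=0$. Lemma A in the appendix gives a smooth field $V$, tangent to $\partial\Pi$, with
$$\operatorname{div}V=c\rho^d-J,\qquad|V|\lesssim\langle y\rangle\rho^d,\qquad|DV|\lesssim\rho^d.$$
For $0\le\tau\le1$ let $m_\tau=(1-\tau)c\rho^d+\tau J$ and $v_\tau=V/m_\tau$. Then $|v_\tau|\lesssim\langle y\rangle$ and $|Dv_\tau|\lesssim1$. So the flow $G_\tau$ of $v_\tau$ consists of bi-Lipschitz diffeomorphisms of $\overline\Pi$ that change $\langle y\rangle$ and $\langle x\rangle$ by bounded factors.

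From $\partial_\tau m_\tau+\operatorname{div}(m_\tau v_\tau)=0$ we get $(J\circ G_1)\det DG_1=c\rho^d$. Thus $H=F\circ G_1$ satisfies (3). ∎

We will use $H$ to transport coefficients. Given a matrix function $B$ on $\Omega$, define $A$ on $O$ by
$$A\circ H=DH\,B\,DH^{\mathsf T}.\tag{6}$$
By (3), $A$ is strictly elliptic if $\rho^2B$ is. For $u=\tilde u\circ H$ and $v=\tilde v\circ H$ we have
$$a(\tilde u,\tilde v)=c\int_\Omega(B\nabla u\mid\nabla v)\,\rho^d\,dx,\qquad(\tilde u\mid\tilde v)=c\int_\Omega u\bar v\,\rho^d\,dx.\tag{7}$$

## 4. Operators with empty spectrum

The following is a form of the classical argument by analytic deformation.

**Lemma 9.** *Let $\mathcal V\subseteq\mathcal H$ be a dense and compact embedding of Hilbert spaces. For $\operatorname{Re}s>-1$ let $q_s$ be bounded coercive forms on $\mathcal V$ that depend holomorphically on $s$, and let $L_s$ be the associated operators in $\mathcal H$. Suppose that*

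1. *$L_{s+i\tau}$ is unitarily equivalent to $L_s$ for all real $\tau$,*
2. *$\inf_{f\neq0}\operatorname{Re}q_s(f,f)/\|f\|_{\mathcal H}^2\to\infty$ as $s\to+\infty$.*

*Then $L_0$ has empty spectrum.*

*Proof.* The operators $L_s^{-1}$ are compact and holomorphic in $s$, and $\|L_s^{-1}\|\to0$ as $s\to+\infty$. Fix $z\in\mathbb C$. By the analytic Fredholm theorem, the set of $s$ for which $1-zL_s^{-1}$ is not invertible is discrete. This set is invariant under all vertical translations, so it is empty. ∎

### 4.1. Complex coefficients

Let $\theta$ be as in Theorem 2. Take $n=d-1$ if $\theta>\pi/(d-1)$ and $n=d$ otherwise. Fix $\gamma\in(1/n,\theta/\pi)$, and let $\beta$ and $O$ be given by Proposition 6. On $\overline\Omega$ put
$$\zeta=x_d-ix_1,\qquad\rho=x_d^{-\beta}|\zeta|^{-\gamma},\qquad b=x_d^{2\beta}\zeta^{2\gamma},\qquad\mathcal D=\partial_d-i\partial_1.$$
Then $|\zeta|\approx|x|$, so Proposition 6 provides a map $H$ for this $\rho$. Moreover,
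$$|b|=\rho^{-2},\qquad|\arg b|\le\pi\gamma,\qquad\mathcal D\zeta=0.$$

The density $\rho^d$ in (7) is not holomorphic in $x_1$. We will be able to remove it because the form below contains $\partial_1$ and $\partial_d$ only through $\mathcal D$. Its integrand is degenerate, but this can be repaired by a null Lagrangian. For $K\ge1$ let $P=\operatorname{diag}(1,K,\dots,K,1)$.

**Lemma 10.** *There is a smooth matrix function $S=-S^{\mathsf T}$ on $\overline\Omega$ with $|P^{-1}SP^{-1}|\le C_0|b|/K$, where $C_0$ does not depend on $K$, such that $B=bP^2+S$ satisfies*
$$\int_\Omega(B\nabla u\mid\nabla v)\rho^d\,dx=\int_\Omega b\,\big(\mathcal Du\,\overline{\mathcal Dv}+K^2(\nabla'u\mid\nabla'v)\big)\rho^d\,dx\tag{8}$$
*for all $u,v\in C_0^\infty(\Omega)$.*

*Proof.* Let $m_{jk}=\partial_ju\,\partial_k\bar v-\partial_ku\,\partial_j\bar v$. Then
$$\mathcal Du\,\overline{\mathcal Dv}=\partial_1u\,\partial_1\bar v+\partial_du\,\partial_d\bar v+i\,m_{d1},\qquad\partial_2m_{d1}+\partial_dm_{12}+\partial_1m_{2d}=0.$$
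Since $d\ge3$, the function $w=b\rho^d$ does not depend on $x_2$. Multiplying the second identity by $x_2w$ and integrating by parts, we get
$$i\int_\Omega w\,m_{d1}=-i\int_\Omega x_2\,\big(\partial_dw\;m_{12}+\partial_1w\;m_{2d}\big).$$
The right-hand side equals $\int_\Omega(S\nabla u\mid\nabla v)\rho^d$ for a skew-symmetric $S$ whose entries vanish outside the second row and column. Hence $P^{-1}SP^{-1}=S/K$. Finally, $|x_2|\le x_d$ and $|\nabla w|\lesssim|w|/x_d$ give $|S|\le C_0|b|$. ∎

*Proof of Theorem 2.* Define $A$ by (6), with $B$ from Lemma 10. It is bounded, and it is smooth on $\overline O\setminus\{x_*\}$.

*Step 1: Ellipticity.* Let $\varepsilon=C_0/K$, $\xi\in\mathbb C^d$ and $\eta=P\,DH^{\mathsf T}\xi$. Then $|b||\eta|^2\approx|\xi|^2$. As $P$ and $DH$ are real and $S$ is skew-symmetric,
$$\big|(A\xi\mid\xi)-b|\eta|^2\big|\le\varepsilon|b||\eta|^2,\qquad|(A\xi\mid\bar\xi)|=|b\,(\eta\mid\bar\eta)|\le|b||\eta|^2.$$
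For $\varepsilon<\cos\pi\gamma$ it follows that $A$ is strictly elliptic, with
$$|\arg(A\xi\mid\xi)|\le\pi\gamma+\arcsin\varepsilon,\qquad\mu(A)\ge\cos\pi\gamma-\varepsilon.$$
Since $\pi\gamma<\theta$, we obtain the asserted bounds by fixing $K$ large.

*Step 2: Removing the density.* Define a unitary map $\tilde u\mapsto f$ from $L^2(O)$ onto $L^2(\Omega)$ by
$$c^{1/2}\,\tilde u\circ H=x_d^{\beta d/2}\zeta^{\gamma d/2}f.$$
It is unitary because the factor on the right has modulus $\rho^{-d/2}$, and it maps $C_0^\infty(O)$ onto $C_0^\infty(\Omega)$. Since $\mathcal D\zeta=0$, identities (7) and (8) show that it transforms $a$ into $q_0$, where
$$q_s(f,g)=\int_\Omega(\zeta+s)^{2\gamma}\,(\mathcal Gf\mid\mathcal Gg)\,dx,\qquad\mathcal Gf=x_d^\beta\Big(\mathcal Df+\frac{\beta d}{2x_d}f,\ K\nabla'f\Big).$$
Note that $\mathcal G$ commutes with translations in $x_1$.

*Step 3: Application of Lemma 9.* Let $\mathcal V$ be the image of $W^{1,2}_0(O)$. It is compactly embedded in $L^2(\Omega)$ and contains $C_0^\infty(\Omega)$ densely. On test functions its squared norm is comparable to $\operatorname{Re}q_0(f,f)\approx\int|\zeta|^{2\gamma}|\mathcal Gf|^2$.

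For $\operatorname{Re}s>-1$ we have $\operatorname{Re}(\zeta+s)>0$, and $|\zeta+s|\approx|\zeta|$ locally uniformly in $s$. So the $q_s$ extend to a holomorphic family of bounded coercive forms on $\mathcal V$. The translation $f\mapsto f(\cdot-\tau e_1)$ is unitary on $L^2(\Omega)$, preserves $\mathcal V$ and transforms $q_s$ into $q_{s-i\tau}$. This gives the first hypothesis.

On $\Omega$ we have $|x_2|<x_d$. Poincaré's inequality in $x_2$ therefore yields, for $s>0$,
$$\operatorname{Re}q_s(f,f)\ge\cos(\pi\gamma)\int_\Omega(x_d+s)^{2\gamma}x_d^{2\beta-2}|f|^2\,dx\ge\cos(\pi\gamma)\,s^{2(\gamma+\beta-1)}\|f\|_2^2.$$
As $\gamma>1-\beta$, the second hypothesis holds as well. Hence $L_0$, and with it $L$, has empty spectrum. ∎

### 4.2. Real coefficients

We use the following theorem of Filonov [F]. In every dimension $k\ge3$ there are a continuous, real symmetric, positive definite matrix function $G$ on $\mathbb R^k$, a number $\nu>0$ and a non-zero $\psi\in C_0^\infty(\mathbb R^k)$ with $-\operatorname{div}(G\nabla\psi)=\nu\psi$.

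*Proof of Theorem 4.* *Step 1: A tube in $O$.* Take $k=d-2$ and an open cube $Q\subseteq\mathbb R^k$ containing $\operatorname{supp}\psi$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. For large $C$ the map
$$(w,\varphi)\mapsto\big(\sqrt{w_1+C}\cos\varphi,\ \sqrt{w_1+C}\sin\varphi,\ w_2,\dots,w_k\big)$$
embeds $\overline Q\times\mathbb T$ into $\mathbb R^{d-1}$ with constant Jacobian. After a similarity, its image lies in $\{\langle x'\rangle<x_d<3\}$.

Apply Proposition 6 with $n=d$, $\gamma=1/4$ and a function $\rho$ that equals $\langle x_1\rangle^{-1/4}$ for $x_d\le3$. Move the resulting quasiball into $O$ by a similarity. We obtain an embedding $H$ of $\mathbb R\times Q\times\mathbb T$ onto an open subset of $O$ that satisfies (3) with $\rho=\langle x_1\rangle^{-1/4}$.

*Step 2: The coefficients.* Introduce the variable $r=\int_0^{x_1}\rho$, so that $\langle r\rangle^{2/3}\approx\rho^{-2}$, and let $\kappa=\rho^{(d-1)/2}$. The function $\partial_r^2\kappa/\kappa$ is bounded. Define real functions $b_1,b_2$ of $x_1$ by
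$$(\nu+1)b_1+ib_2=C_1(1-ir)^{2/3}-\partial_r^2\kappa/\kappa.\tag{9}$$
For large $C_1$ we have $b_1\approx\rho^{-2}$ and $|b_2|\lesssim\rho^{-2}$. Let $B$ be the real matrix determined by
$$\begin{aligned}(B\nabla u\mid\nabla v)={}&\rho^{-2}\partial_1u\,\partial_1\bar v+b_1\big((G\nabla_wu\mid\nabla_wv)+\partial_\varphi u\,\partial_\varphi\bar v\big)\\&+b_2w_1\big(\partial_{w_1}u\,\partial_\varphi\bar v-\partial_\varphi u\,\partial_{w_1}\bar v\big).\end{aligned}$$
Define $A$ by (6) on the image of $H$, and as the identity elsewhere. Then $A$ is real and strictly elliptic.

*Step 3: Separation of variables.* Let $g\in C_0^\infty(\mathbb R)$, $f=g(r)/\kappa$ and $u=f\,\psi(w)e^{i\varphi}$. After integration by parts, the last term of $B$ acts on $u$ as $b_2\partial_\varphi$. Hence, by (9),
$$\begin{aligned}-\rho^{-d}\operatorname{div}(\rho^dB\nabla u)&=\Big(-\kappa^{-2}\partial_r(\kappa^2\partial_rf)+\big((\nu+1)b_1+ib_2\big)f\Big)\psi e^{i\varphi}\\&=\kappa^{-1}(L_0g)\,\psi e^{i\varphi},\end{aligned}\tag{10}$$
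where $L_0=-\partial_r^2+C_1(1-ir)^{2/3}$. This operator has empty spectrum in $L^2(\mathbb R)$. Indeed, Lemma 9 applies to the forms
$$q_s(g,h)=\int_{\mathbb R}g'\bar h'+C_1(1+s-ir)^{2/3}g\bar h\,dr$$
on $W^{1,2}(\mathbb R)\cap L^2(\langle r\rangle^{2/3}dr)$.

Let $\mathcal Jg=u\circ H^{-1}$, extended by zero. Then $\mathcal J$ is a multiple of an isometry $L^2(\mathbb R)\to L^2(O)$, and it maps test functions to test functions. Passing to adjoints changes the sign of $b_2$. So (10) gives
$$L\mathcal Jg=\mathcal JL_0g,\qquad L^*\mathcal Jg=\mathcal JL_0^*g\tag{11}$$
for $g\in C_0^\infty(\mathbb R)$. By cut-off and mollification, this space is a core for $L_0$ and $L_0^*$. Thus (11) holds on their respective domains.

Put $X=\mathcal JL^2(\mathbb R)$. Then $T(t)\mathcal J=\mathcal Je^{-tL_0}$. A holomorphic semigroup whose generator has empty spectrum has growth bound $-\infty$, which gives the decay on $X$.

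Finally, suppose that $(L-z)^mv=0$. Every $g\in L^2(\mathbb R)$ can be written as $(L_0^*-\bar z)^mh$. Therefore $(v\mid\mathcal Jg)=(v\mid(L^*-\bar z)^m\mathcal Jh)=0$. ∎

## 5. Existence of eigenvalues

Now let $O$ and $A$ be arbitrary, and let $\Delta_O$ be the Dirichlet Laplacian. By the Lax–Milgram lemma, $L^{-1}=(-\Delta_O)^{-1/2}Y(-\Delta_O)^{-1/2}$ with $Y$ bounded. Comparing $O$ with a cube, we see that the singular values satisfy
$$s_j(L^{-1})\lesssim j^{-2/d}.\tag{12}$$

Put $k=d+1$. For $x\in\mathbb R^d$ and $h>0$ let $L_{x,h}$ be the Dirichlet operator on $O_{x,h}=(O-x)/h$ with coefficients $A_h=A(x+h\,\cdot)$. We regard $R_{x,h}=(1+L_{x,h})^{-1}$ as an operator on $L^2(\mathbb R^d)$ by restriction and extension by zero. Let $Q=[0,1]^d$.

**Lemma 11.** *The numbers $\operatorname{tr}(\mathbf 1_QR_{x,h}^k)$ are bounded uniformly in $x$ and $h$. For almost every $x$,*
$$\lim_{h\to0}\operatorname{tr}(\mathbf 1_QR_{x,h}^k)=\mathbf 1_O(x)\,(2\pi)^{-d}\int_{\mathbb R^d}\big(1+(A(x)\xi\mid\xi)\big)^{-k}d\xi.$$

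*Proof.* Let $W=e^{-\delta\langle\cdot\rangle}$. For small $\delta>0$ and $0\le j<k$, the forms
$$a_{h,j}(u,v)=\int u\bar v+\big(A_h(\nabla u+j\delta u\nabla\langle\cdot\rangle)\mid\nabla v-j\delta v\nabla\langle\cdot\rangle\big)$$
are bounded and coercive on $W^{1,2}_0(O_{x,h})$, uniformly in $x$ and $h$. Their solution operators $R^{(j)}$ satisfy $W^jR_{x,h}=R^{(j)}W^j$.

Put $C_j=(1-\Delta)^{1/2}R^{(j)}$ and $Y=W(1-\Delta)^{-1/2}$. The $C_j$ are uniformly bounded on $L^2(\mathbb R^d)$. We have $Y\in\mathcal S_k$ by [Si, Thm. 4.1], because $W$ and $\langle\xi\rangle^{-1}$ lie in $L^k(\mathbb R^d)$. Now $W^kR_{x,h}^k=(YC_{k-1})\cdots(YC_0)$, and hence
$$\operatorname{tr}(\mathbf 1_QR_{x,h}^k)=\operatorname{tr}\big((C_{k-1}Y)\cdots(C_1Y)(C_0\mathbf 1_QW^{-k}Y)\big).$$
This gives the uniform bound. If the $C_j$ converge strongly, each factor converges in $\mathcal S_k$, and the trace converges. It remains to find the limit of $u_h=R^{(j)}f$ in $W^{1,2}(\mathbb R^d)$ for fixed $f\in L^2(\mathbb R^d)$.

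At almost every $x\notin O$ the set $O$ has density zero. At such a point, coercivity gives $\|u_h\|_{1,2}\lesssim\|\mathbf 1_{O_{x,h}}f\|_2\to0$.

Next let $x\in O$ be a Lebesgue point of $A$. Let $u$ solve the corresponding problem on $\mathbb R^d$ with the constant matrix $A(x)$. Every $\phi\in C_0^\infty(\mathbb R^d)$ is supported in $O_{x,h}$ for small $h$, and $A_h\to A(x)$ in $L^2$ on its support. Testing both equations with $u_h-\phi$, we obtain
$$\|u_h-\phi\|_{1,2}\lesssim\|u-\phi\|_{1,2}+o(1)\qquad(h\to0).$$
Thus $u_h\to u$. The trace therefore converges to $\operatorname{tr}(\mathbf 1_Q(1-\operatorname{div}A(x)\nabla)^{-k})$, which is the stated Fourier integral. ∎

*Proof of Theorem 3.* By (12), $(1+h^2L)^{-k}$ is of trace class. We have $\int\mathbf 1_{x+hQ}\,dx=h^d$, so rescaling gives
$$h^d\operatorname{tr}(1+h^2L)^{-k}=\int_{\mathbb R^d}\operatorname{tr}(\mathbf 1_QR_{x,h}^k)\,dx.$$
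The integrand vanishes if $\operatorname{dist}(x,O)>\sqrt d\,h$. By Lemma 11, dominated convergence applies. The trace formula follows on using polar coordinates and the identity
$$\int_0^\infty(1+\alpha r^2)^{-k}r^{d-1}\,dr=\alpha^{-d/2}\int_0^\infty(1+r^2)^{-k}r^{d-1}\,dr\qquad(\operatorname{Re}\alpha>0).$$

Let $z_j$ be the eigenvalues of $L$, ordered by modulus. Weyl's inequality $\prod_{i\le j}|z_i|^{-1}\le\prod_{i\le j}s_i(L^{-1})$ and (12) give $|z_j|\gtrsim j^{2/d}$. This means $\mathcal N(R)\lesssim R^{d/2}$.

By Lidskii's theorem, $\operatorname{tr}(1+h^2L)^{-k}=\sum_j(1+h^2z_j)^{-k}$. Let $h^2=\tau/R$ with $\tau\ge1$. Since $\operatorname{Re}z_j>0$,
$$|\operatorname{tr}(1+h^2L)^{-k}|\le\mathcal N(R)+h^{-2k}\sum_{|z_j|>R}|z_j|^{-k}\le\mathcal N(R)+C\tau^{-k}R^{d/2}.$$
If $\mathcal W(A)\ne0$, the left-hand side is at least $\frac12c_d|\mathcal W(A)|\,\tau^{-d/2}R^{d/2}$ once $R/\tau$ is large. As $k>d/2$, fixing a large $\tau$ gives $\mathcal N(R)\gtrsim R^{d/2}$ for all large $R$. ∎

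*Proof of Theorem 1.* Suppose that $|1-2/p|\ge\cos(\pi/d)$ and that $A$ is $p$-elliptic. For real $\xi\ne0$, condition (1) says that
$$\cos\arg(A(x)\xi\mid\xi)\ge\mu(A)>\cos(\pi/d).$$
Hence $(A(x)\xi\mid\xi)^{-d/2}$ has positive real part, and $\mathcal W(A)\ne0$. Theorem 3 gives the second statement, which implies the third.

If instead $|1-2/p|<\cos(\pi/d)$, choose $\theta\in(\pi/d,\pi/2)$ with $\cos\theta>|1-2/p|$. By (1), the operator from Theorem 2 is $p$-elliptic. It has no eigenvalue. ∎

## Appendix: A weighted divergence equation

The proof below is a chain decomposition of the kind used for John domains in [DRS].

**Lemma A.** *Let $1/d<1-\beta<\gamma<1$ and $m=\langle y\rangle^{-\beta d}\langle x\rangle^{-\gamma d}$. Suppose that $f\in C^\infty(\overline\Pi)$ satisfies $|f|+\langle y\rangle|\nabla f|\lesssim m$ and $\int_\Pi f=0$. Then there is a smooth field $V$ on $\overline\Pi$ with $V_d=0$ on $\partial\Pi$ and*
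$$\operatorname{div}V=f,\qquad|V|\lesssim\langle y\rangle m,\qquad|DV|\lesssim m.$$

*Proof.* Since $\beta d<d-1$ and $\gamma>1-\beta$, we have for $r\ge1$
$$\int_{|y|\le r}\langle y\rangle^{-\beta d}\,dy\lesssim r^{d-1-\beta d},\qquad\int_{\langle x\rangle\ge r}m\,dx\lesssim r^{d(1-\beta-\gamma)}.\tag{13}$$

*Step 1: Chains.* Tile $\overline\Pi$ by the maximal closed dyadic cubes $Q$ with $4\operatorname{diam}Q\le\min_Q\langle y\rangle$. On $2Q$ the side length $\ell_Q$ is comparable to $\langle y\rangle$, and $m$ is comparable to a constant. The cubes $2Q$ have bounded overlap. Fix a cube $Q_*$ containing $0$.

For a cube $Q$ with centre $x$, consider the polygon from $x$ to $x+\langle x\rangle e_d$ and from there to $0$. Choose a chain $Q=Q_0,\dots,Q_l=Q_*$ of distinct cubes that meet this polygon, such that consecutive cubes touch. We claim that for every cube $Q'$,
$$\sum_{Q:\ Q'\text{ in the chain of }Q}\ \int_Qm\lesssim\int_{Q'}m.\tag{14}$$

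Let $x^0=(x_1^0,y^0)\in Q'$ lie on the polygon of $Q$. If it lies on the first segment, then $|x-x^0|\le\langle y^0\rangle$, $\langle y\rangle\le\langle y^0\rangle$ and $\langle x\rangle\approx\langle x^0\rangle$. By the first estimate in (13), all such $Q$ together have mass $\lesssim\ell_{Q'}^{d-\beta d}\langle x^0\rangle^{-\gamma d}\approx\int_{Q'}m$.

If $x^0$ lies on the second segment, then $|x^0|\le2x^0_d$, and so $\ell_{Q'}\approx\langle x^0\rangle\lesssim\langle x\rangle$. By the second estimate in (13), all such $Q$ together have mass $\lesssim\ell_{Q'}^{d(1-\beta-\gamma)}\approx\int_{Q'}m$. This proves (14).

*Step 2: Decomposition.* Take a smooth partition of unity $\phi_Q$ on $\overline\Pi$ with $\operatorname{supp}\phi_Q\subseteq\frac32Q$ and $|\nabla\phi_Q|\lesssim1/\ell_Q$. For touching cubes $Q,Q'$ choose a bump $\eta_{QQ'}$ of integral $1$, adapted to the scale $\ell_Q$ and supported in the interior of $2Q\cap2Q'\cap\Pi$.

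Start with the pieces $f\phi_Q$, and move each mass $c_Q=\int f\phi_Q$ along the chain of $Q$. That is, subtract $c_Q\eta_{Q_iQ_{i+1}}$ from the piece of $Q_i$ and add it to the piece of $Q_{i+1}$. We have $|c_Q|\lesssim\int_Qm$ and $\sum c_Q=0$. By (14), we obtain a locally finite decomposition $f=\sum f_Q$ into smooth functions with
$$\operatorname{supp}f_Q\subseteq(2Q)^\circ\cap\overline\Pi,\qquad\int_\Pi f_Q=0,\qquad|f_Q|+\ell_Q|\nabla f_Q|\lesssim m.$$

*Step 3: Solution on a box.* For each $i$ choose a bump $\eta_i(x_i)$ of integral $1$, adapted to the scale $\ell_Q$ and supported inside the $i$-th side of the box $2Q\cap\overline\Pi$. Put
$$g_0=f_Q,\qquad g_i=\eta_1\cdots\eta_i\int f_Q\,dx_1\cdots dx_i.$$
Then $g_d=0$, and $g_{i-1}-g_i$ has integral zero in $x_i$. Let $V_{Q,i}$ be its primitive in $x_i$, starting at the lower end of the side.

The field $V_Q$ is supported in $(2Q)^\circ\cap\overline\Pi$, and its last component vanishes on $\partial\Pi$. It satisfies $\operatorname{div}V_Q=f_Q$ and $|V_Q|+\ell_Q|DV_Q|\lesssim\ell_Qm$. So $V=\sum V_Q$ has the required properties. ∎

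## References

[Agm] S. Agmon, On the eigenfunctions and on the eigenvalues of general elliptic boundary value problems, *Comm. Pure Appl. Math.* 15 (1962).

[Agr] M. S. Agranovich, Spectral problems in Lipschitz domains, *Sovrem. Mat. Fundam. Napravl.* 39 (2011), 11–35.

[AM] M. S. Agranovich, A. S. Markus, On spectral properties of elliptic pseudo-differential operators far from self-adjoint ones, *Z. Anal. Anwend.* 8 (1989), 237–260.

[BB] C. M. Bender, S. Boettcher, Real spectra in non-Hermitian Hamiltonians having PT symmetry, *Phys. Rev. Lett.* 80 (1998).

[BH] M. Bonk, J. Heinonen, Smooth quasiregular mappings with branching, *Publ. Math. IHÉS* 100 (2004).

[CD] A. Carbonaro, O. Dragičević, Convexity of power functions and bilinear embedding for divergence-form operators with complex coefficients, *J. Eur. Math. Soc.* 22 (2020).

[CM] A. Cialdea, V. Maz'ya, Criterion for the $L^p$-dissipativity of second order differential operators with complex coefficients, *J. Math. Pures Appl.* 84 (2005).

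[DP] M. Dindoš, J. Pipher, Regularity theory for solutions to second order elliptic operators with complex coefficients and the $L^p$ Dirichlet problem, *Adv. Math.* 341 (2019).

[DRS] L. Diening, M. Růžička, K. Schumacher, A decomposition technique for John domains, *Ann. Acad. Sci. Fenn. Math.* 35 (2010).

[DS] N. Dunford, J. T. Schwartz, *Linear Operators, Part II*, Interscience, 1963.

[E] M. Egert, On $p$-elliptic divergence form operators and holomorphic semigroups, *J. Evol. Equ.* 20 (2020).

[F] N. Filonov, Second-order elliptic equation of divergence form having a compactly supported solution, *J. Math. Sci.* 106 (2001).

[GK] I. C. Gohberg, M. G. Krein, *Introduction to the Theory of Linear Nonselfadjoint Operators*, AMS, 1969.

[H] I. W. Herbst, Dilation analyticity in constant electric field I, *Comm. Math. Phys.* 64 (1979).

[M] J. Moser, On the volume elements on a manifold, *Trans. Amer. Math. Soc.* 120 (1965).

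[RV] M. Romney, V. Vellis, Bi-Lipschitz embedding of the generalized Grushin plane into Euclidean spaces, *Math. Res. Lett.* 24 (2017).

[Se] R. Seeley, A simple example of spectral pathology for differential operators, *Comm. Partial Differential Equations* 11 (1986).

[Si] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.

[Sj] J. Sjöstrand, Spectral properties of non-self-adjoint operators, arXiv:1002.4844.

[T] P. Tukia, A quasiconformal group not isomorphic to a Möbius group, *Ann. Acad. Sci. Fenn. Ser. A I Math.* 6 (1981).

[W] J.-M. Wu, Bilipschitz embedding of Grushin plane in $\mathbb R^3$, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 14 (2015).
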